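\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sgn}{\operatorname{sgn}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title{Fiberedness as convergence of a state sum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020MSC: 57K10, 57K16, 57K30}

\begin{document}
\begin{abstract}
Call a knot nice if it is the closure of a braid on which one of Park's inverted state sums converges. We prove that a knot is nice if and only if it is fibered, as conjectured by Orland, San Mart\'in Su\'arez, Saunders-A'Court and Svoboda. Convergence is decided in the Gaussian limit, where the R-matrix reduces to the Burau matrix. To construct the required braids, we show that any two open books of a closed oriented 3-manifold can be isotoped so that the binding of each is positively transverse to the pages of the other. In particular, every open book of $S^3$ can be braided, which answers a question going back to Rudolph and to Montesinos and Morton.
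\end{abstract}
\maketitle

\section{Introduction}

The Gukov--Manolescu series $F_K(x,q)$ of a knot $K$ was proposed in~\cite{GM} as a resummation of the Melvin--Morton--Rozansky expansion, whose first term is the reciprocal of the Alexander polynomial. It is usually computed by Park's inverted state sum~\cite{Park}, an R-matrix sum on a closed braid in which some of the occupation numbers are negative. This sum is meaningful when finitely many states contribute to each power of $x$. A knot that has such a braid is called \emph{nice}; the exact definition is in Section~\ref{sec:sums}.

Park showed that closures of homogeneous braids and fibered knots with at most 10 crossings are nice. Orland, San Mart\'in Su\'arez, Saunders-A'Court and Svoboda~\cite{OSSS} reached 12 crossings by a computer search and conjectured the following statement. The problem is recorded as open in~\cite{Park2,KH}, and convergent sums for links are studied in~\cite{PS}.

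\begin{theorem}\label{thm-1}
A knot in $S^3$ is nice if and only if it is fibered.
\end{theorem}

We start from the idea by which Kashaev~\cite{Kashaev} computed the universal invariant of the affine group. On Fock space, the R-matrix at $q=1$ is the linear substitution given by the Burau matrix. A state sum is then a Gaussian integral, governed by the motion of a single boson. Related free boson models appear in~\cite{Roz,LW,Park}. The order in $x$ of a term of Park's sum does not involve $q$, so convergence can be tested in this Gaussian limit. When the test succeeds, the geometric series for the covariance still converges after the Burau matrix is lifted to the group ring of the knot group. This kills the Novikov homology and forces the knot to be fibered.

For the converse, we need a braid word along which every closed path of the boson has positive degree in $x$. We obtain it from a loop of complex polynomials whose critical values rotate monotonically. The existence of such a loop comes from our second result.

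\begin{theorem}\label{thm-2}
Any two open books of a closed connected oriented 3-manifold can be isotoped, separately, so that their bindings are disjoint and the binding of each is positively transverse to the pages of the other.
\end{theorem}

Take the second open book to be that of the unknot in $S^3$. Then Theorem~\ref{thm-2} says that every fibered link has a braid axis transverse to all its fibers. Building on~\cite{Ram}, Bode~\cite{Bode} proved that this property is equivalent to mutual braiding in the sense of Rudolph~\cite{Rud}, to a branched covering property inspired by Montesinos and Morton~\cite{MM}, and to being the closure of a P-fibered braid. It was known for closures of homogeneous braids, for fibered links of braid index at most three~\cite{Bode}, and for canonically fibered links and some links built from them~\cite{BH}. We obtain it for all fibered links. In particular, the hypothesis of P-fiberedness in~\cite{KH} holds for every fibered knot.

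The proof of Theorem~\ref{thm-2} combines two familiar moves. One is Alexander's braiding trick~\cite{Alex}, extended to open books in~\cite{Pav}. The other is the stabilisation that removes negative intersections of a braid axis with one Seifert surface~\cite{Ben,BM}. The difficulty is that braiding either binding tends to unbraid the other. We therefore modify both at once, weaving them into each other along a common surface.

\subsection*{Outline}
Section~\ref{sec:sums} recalls the inverted state sum and reduces its convergence to a one-particle condition. Section~\ref{sec:poly} turns a P-fibered braid into a weighted braid word. Section~\ref{sec:tongues} contains the version of Alexander's trick that we need. Theorem~\ref{thm-1} is proved in Section~\ref{sec:thm1}, using Theorem~\ref{thm-2}. The latter is proved in Section~\ref{sec:thm2}, which depends only on Section~\ref{sec:tongues}.

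\section{Inverted state sums}\label{sec:sums}

We follow the conventions of~\cite[Section~2.1]{OSSS}. Let $K$ be the closure of a word in the Artin generators of $B_n$, drawn upwards. The crossings divide the closed diagram into \emph{segments}. Let $b$ be the leftmost segment at the bottom.

A \emph{state} $s$ assigns an integer to each segment, subject to $i+j=i'+j'$ at each crossing. Here $i,j$ are the left and right values below the crossing, and $i',j'$ are those above it. The over-strand runs from $i$ to $j'$ at a positive crossing and from $j$ to $i'$ at a negative one. Accordingly, we put $k=i-j'$ or $k=j-i'$.

An \emph{inversion datum} assigns a sign to each segment so that every crossing is of one of two kinds.
\begin{itemize}
\item At a \emph{regular} crossing, each strand keeps its sign.
\item At a \emph{singular} crossing, the signs are the same below and above. From left to right they are $(-,+)$ if the crossing is positive and $(+,-)$ if it is negative.
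\end{itemize}
A state is \emph{valid} if it is non-negative on the positive segments, negative on the negative segments, and has $k\ge0$ at every regular crossing. The ground state $s_0$ is the valid state with values in $\{0,-1\}$. Let $\Omega$ be the set of valid states with $s(b)=s_0(b)$.

The inverted state sum has one non-zero term for each $s\in\Omega$, and the order of that term at $x=0$ is
\begin{equation}\label{eq:d}
d(s)=\frac{1-n}2+\sum_c\sgn(c)\,\frac{j+j'+1}2,
\end{equation}
where $c$ runs over the crossings. The knot is \emph{nice} if, for some word and some inversion datum, $d$ is non-negative on $\Omega$ and every set $\{s\in\Omega: d(s)\le m\}$ is finite.

\subsection{The Gaussian limit}
Identify a pair $(i,j)$ of non-negative values with the monomial $z_1^iz_2^j$. At $q=1$, a positive crossing acts as $x^{1/2}$ times the substitution
\begin{equation}
z_1\mapsto(1-x)z_1+x^{1/2}z_2,\qquad z_2\mapsto x^{1/2}z_1 .
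\end{equation}
After rescaling the variables, this is the Burau block $\left(\begin{smallmatrix}1-x&x\\1&0\end{smallmatrix}\right)$ used in~\cite{Kashaev}. Thus $s$ counts bosons, and $k$ of them jump from the over-strand to the under-strand. The following graph describes the motion of one of them.

The directed graph $\Gamma$ has two nodes for each crossing $c$: a node $o_c$ on the over-strand and a node $u_c$ on the under-strand. Each segment other than $b$ is an edge, directed along $K$ if its sign is $+$ and against $K$ otherwise. There is also an edge $o_c\to u_c$ if $c$ is regular, and an edge $u_c\to o_c$ if $c$ is singular.

One of the two segments at $u_c$ lies on the left of the crossing and the other on the right. To define the \emph{length} of an edge, count $+1$ if it enters a node $u_c$ as its right segment and $-1$ if it leaves a node $u_c$ as its right segment, and add the contributions.

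\begin{lemma}\label{lem:cycles}
The sets $\{s\in\Omega:d(s)\le m\}$ are all finite if and only if every directed cycle of $\Gamma$ has positive length.
\end{lemma}
\begin{proof}
Given $s\in\Omega$, send the flow $s-s_0$ along $K$ and the flow $k(s)-k(s_0)$ from $o_c$ to $u_c$. This flow is conserved at every node. Validity says exactly that it is non-negative in the directions of the edges of $\Gamma$. Indeed, $k(s_0)=0$ at a regular crossing, while at a singular one the signs force $k(s)\le-1=k(s_0)$. So $\Omega$ is identified with the set of non-negative integer circulations on $\Gamma$.

The sum $\sum_c(j'-j)$ vanishes, since it is the change around the closed braid of $\sum_p p\,s_p$, where $s_p$ is the value in position $p$. Hence the linear part of~\eqref{eq:d} equals
\[
\sum_{\sgn(c)=1}j-\sum_{\sgn(c)=-1}j'.
\]
Therefore $d(s)-d(s_0)$ is the total length of the circulation. The lemma follows because the circulations are the sums of simple directed cycles, of which there are finitely many.
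\end{proof}

\section{Loops of polynomials}\label{sec:poly}

Let $g_t$, $t\in\R/\Z$, be a smooth loop of monic complex polynomials of degree $n\ge2$ with simple roots. The braid of roots is \emph{P-fibered} if the map $(z,t)\mapsto\arg g_t(z)$ has no critical points. Equivalently, each critical value of $g_t$ has non-zero angular velocity. We use the following implication of Bode's equivalence theorem.

\begin{theorem}[\cite{Bode}]\label{thm-3}
Suppose that a link $K\subset S^3$ and an unknot are the bindings of two open books, and that each is positively transverse to the pages of the other. Then $K$ is the closure of a P-fibered braid.
\end{theorem}

We also use standard facts about critical values~\cite[Chapters~1 and~5]{LZ}. Monic polynomials with $n-1$ distinct critical values, taken up to translation of $z$, form a covering space of the space of those values. Suppose that the values are non-zero and have distinct arguments. Each critical point $c$ then determines an arc between two roots, namely the component of $g^{-1}([0,g(c)])$ through $c$. These arcs are the edges of a tree $T$ on the roots, which is unchanged when the moduli of the critical values vary.

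When the arguments of two values pass each other, the edge of larger modulus changes by a half-twist about the other edge. If the two edges have no common vertex, the critical points stay apart even when the values collide.

\subsection{Combed polynomials}
Let $\ell$ be the branch of $g^{-1}(\R_{>0})$ that goes to infinity in the positive real direction. Assume that it contains no critical point, so that it starts at a root $z_1$. Assume also that the critical points $c_2,\dots,c_n$ have distinct moduli $r_p=|g(c_p)|$, numbered increasingly. Let $E_p$ be the component of $\{|g|<r_p\}$ containing $z_1$.

Call $g$ \emph{combed} if $E_p$ contains $p-1$ roots for every $p$. When $T$ is defined, this means that each edge has larger modulus than its \emph{ancestors}, the edges that separate it from $z_1$.

For combed $g$, the curve $\partial E_p$ meets $\ell$ once. At $c_p$ it touches a \emph{petal}, a component of $\{|g|<r_p\}$ with a single root. Orient $\partial E_p$ by increasing $\arg g$, and let $a_p\in(0,p-1)$ be the variation of $\arg g/2\pi$ along it from $c_p$ to $\ell$. Then
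\begin{equation}\label{eq:a}
a_p\equiv-\frac{\arg g(c_p)}{2\pi}\pmod 1 .
\end{equation}
Let $\gamma_p$ be the loop that comes from infinity along $\ell$, follows $\partial E_p$ backwards to $c_p$, goes positively round the petal, and returns the same way. Let $\gamma_1$ follow $\ell$ and encircle $z_1$ positively, and put $a_1=0$. The product $\gamma_1\cdots\gamma_{p-1}$ is homotopic to $\partial E_p$. So the $\gamma_p$ are standard generators of the fundamental group of the complement of the roots.

\begin{lemma}\label{lem:word}
Let a knot $K$ be the closure of a P-fibered braid on $n$ strands. Then $K$ has a closed $n$-braid diagram whose segments carry a real function $a$ with the following properties.
\begin{enumerate}
\item The function vanishes in the leftmost position and is strictly monotone along every other segment.
\item Let $(\alpha,\beta)$ be the values just below a crossing $c$. If $c$ is positive, the values just above it are $(\beta-1,\alpha)$, and $\delta_c:=\beta-\alpha-1\ge0$. If $c$ is negative, they are $(\beta,\alpha+1)$, and $\delta_c:=\alpha-\beta\ge0$.
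\item Give the sign $-$ to the segments on which $a$ decreases and $+$ to all others. This is an inversion datum, and each crossing with $\delta_c>0$ is regular.
\item The total variation of $a$ over all segments is at least $n-1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Perturb the loop so that the $n-1$ critical values are always distinct. We may assume that two arguments coincide, or one argument vanishes, only at finitely many times, transversally and one event at a time. By the covering property we may change the moduli freely, provided that two values keep their order by modulus when their arguments coincide. Even this restriction is unnecessary if their edges have no common vertex. Such changes preserve the arguments and the closed braid.

We choose the moduli so that $g_t$ is combed except during the moves (A), (B), (C) below. In each move we use the formulas
\begin{equation}\label{eq:artin}
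(\gamma_p,\gamma_{p+1})\mapsto(\gamma_p\gamma_{p+1}\gamma_p^{-1},\gamma_p),\qquad
(\alpha,\beta)\mapsto(\beta-1,\alpha),
\end{equation}
where $(\alpha,\beta)=(a_p,a_{p+1})$. We record~\eqref{eq:artin} as the crossing $\sigma_p$ and its inverse as $\sigma_p^{-1}$.

(A) \emph{Reordering between events.} Any two orders of the edges of $T$ that put ancestors first are related by interchanges of consecutive edges, neither an ancestor of the other. Let these belong to $c_p$ and $c_{p+1}$. Followed backwards from $\ell$, the curve $\partial E_{p+1}$ runs along the petal of $c_p$ between the parameters $\alpha$ and $\alpha+1$. So the condition on the edges means $\beta\notin[\alpha,\alpha+1]$.

If $\beta>\alpha+1$, the interchange removes the detour round that petal from the path to $c_{p+1}$, and does not affect the path to $c_p$. This is~\eqref{eq:artin}. If $\beta<\alpha$, we get the inverse move. The two critical values change places, so the signs follow the strands and the crossing is regular.

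(B) \emph{Coincidence of two arguments.} If we can order the moduli so that $g_t$ is combed just before the event, we keep that order during the event. Then $g_t$ stays combed, and all $a_p$ and $\gamma_p$ vary continuously.

This is possible except in one case: the two edges are $e=[y,y']$ and $e'=[y',y'']$, the first is an ancestor of the second, and $e'$ must have the smaller modulus at the event. In that case, give $e$ and $e'$ consecutive positions $p$ and $p+1$. Interchange their moduli just before the event and again just after it. The edge $e$ becomes $[y,y'']$ and keeps position $p$, so the polynomial is combed again.

This excursion can be made arbitrarily close to a polynomial with a double critical point, at which $E_p$ touches the petals of both $y'$ and $y''$. We record it as happening at one instant. Beforehand, $0<\beta-\alpha<1$. Suppose that $\beta-\alpha$ is increasing, so that it tends to $1$. The limiting outer curve, followed backwards, meets first the petal of $y'$ and then that of $y''$. After the excursion, the petal of $y''$ has position $p$, and both petals are reached at the parameter $\alpha$ without a detour. This is~\eqref{eq:artin} with $\delta_c=0$.

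Each position keeps its sign. The pair of signs is not $(+,-)$, since $\beta-\alpha$ is increasing. Thus the crossing is regular if the signs agree and singular otherwise. If $\beta-\alpha$ is decreasing, we get the inverse move, and the pair is not $(-,+)$. Again the crossing is allowed.

(C) \emph{Vanishing of an argument.} Nothing happens unless the critical point hits $\ell$, that is, unless its edge contains $z_1$. In that case, give this edge the smallest modulus. At the event, $z_1$ is replaced by the other end of the edge, and $\gamma_p$, $a_p$ are unaffected for $p>2$.

If $a_2$ increases to $1$, we get~\eqref{eq:artin} with $p=1$, values $(0,1)\mapsto(0,0)$ and signs $(+,+)$. If $a_2$ decreases to $0$, we get the inverse move with signs $(+,-)$. Both crossings are allowed and have $\delta_c=0$.

The loops $\gamma_p$ depend only on the combed polynomial, so they return to themselves after one period. The recorded word therefore describes, through the Artin action, the monodromy of the roots. Its closure is $K$, up to a mirror image or reversal fixed by conventions. This ambiguity is harmless, because we may first conjugate the coefficients of $g_t$ or reverse $t$.

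Put $a=a_p$ in position $p$. Property (1) follows from~\eqref{eq:a}, and (2) and (3) have been checked. Since the critical values rotate monotonically, the total variation of $a$ is the number of their passages through $\R_{>0}$. Each pass changes by a transposition the matching of the roots with the $n$ ends of $g_t^{-1}(\R_{>0})$ at infinity. After one period the roots are permuted by an $n$-cycle, which gives (4).
\end{proof}

\section{Tongues in open books}\label{sec:tongues}

Let $K$ now be the binding of an open book $\theta\colon M\setminus K\to\R/\Z$. Let $F_s$ be the closure of $\theta^{-1}(s)$, oriented so that $\partial F_s=K$. Fix an arc $\rho\subset K$. A \emph{tongue} at level $s$ is a disc $N\subset F_s$ with $N\cap K=\rho$.

Let $J$ be an oriented link disjoint from $K$, made of finitely many ascending and descending arcs or circles for $\theta$. A tongue at level $s$ is \emph{adapted} to $J$ if it contains the descending points of $J\cap F_s$ in its interior, has the extrema at that level on its boundary, and contains no ascending points.

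Two tongues at the same level \emph{differ by an exchange} if they have the form
\[
N^\pm=N^0\cup A\cup e^\pm .
\]
Here $N^0$ is a tongue, $A$ is a disc disjoint from $N^0$, and $e^-,e^+$ are disjoint bands that join $N^0$ to $A$ and miss $J$.

Take regular levels $s_i$ of $\theta|_J$, indexed cyclically, and adapted tongues $N_i$ at these levels. Choose disjoint subarcs $\rho_i\subset\rho$. Narrow $N_i$ near $K$, without crossing $J$, so that it meets $K$ in $\rho_i$. Let $K'$ be obtained by pushing $K$ across all the narrowed tongues.

\begin{lemma}\label{lem:tongue}
Suppose that each interval $[s_i,s_{i+1}]$ has length less than $1/2$ and has an interior point $s^*$ with the following properties.
\begin{enumerate}
\item The maxima of $\theta|_J$ in the interval lie below $s^*$, and the minima lie above it.
\item The tongues $N_i$ and $N_{i+1}$ extend to isotopies of adapted tongues over $[s_i,s^*]$ and $[s^*,s_{i+1}]$, respectively.
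\item The two tongues obtained at level $s^*$ coincide or differ by an exchange.
\end{enumerate}
Suppose also that they coincide in at least one interval. Then, for an order of the $\rho_i$ along $\rho$ that depends only on the exchanges, $J$ is positively transverse to the pages of an open book with binding $K'$ that is isotopic to $(K,\theta)$.
\end{lemma}
\begin{proof}
Pull $K'$ back to $K$ across the tongues. To describe the effect on $J$, join the points of $J\cap N_i$ to $\rho_i$ by disjoint arcs in the narrowed tongue. Near each of these points, a short descending piece of $J$ is replaced by three pieces: an \emph{outgoing} copy of the arc just above $s_i$, a small ascending loop round $K$, and a \emph{returning} copy of the arc just below $s_i$.

For fixed $i$, these strands run in parallel through a tube. We may insert a braid in the tube just before the outgoing arcs, and its inverse in the loops near the level $s_i+1/2$. The loops remain ascending. Straightening the first braid changes the outgoing arcs by the corresponding mapping class of the punctured disc $N_i$. Hence the outgoing and returning arc systems at level $s_i$ can be chosen independently.

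Now fix one interval. At level $s^*$, choose disjoint arcs from $\rho_i$ to $\rho_{i+1}$, one through each descending point. We require their first halves to lie in the lower tongue and their second halves in the upper tongue. If the tongues coincide, take nested arcs. In the case of an exchange, take nested arcs through the points of $N^0$. Outside them, take a parallel family passing through $e^-$, the points of $A$, and $e^+$.

The last choice is possible if $\rho_i,e^-,e^+,\rho_{i+1}$ occur in this order, in one direction or the other, on $\partial N^0$. This prescribes the relative order of $\rho_i$ and $\rho_{i+1}$. One interval imposes no condition, so all the prescriptions can be met together.

Carry the first halves down to level $s_i$ by an isotopy inside the tongues. Their ends on $K$ stay fixed, and their other ends follow the descending strands. By (1), no strand ends on the way. At a maximum, a new descending point enters through the boundary of the tongue. Join it to $\rho_i$ by an arc following that boundary, outside the arcs already present, and carry this arc down as well. Use the resulting arcs at level $s_i$ as the outgoing system.

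Each arc sweeps out a rectangle. Three of its sides lie on the link: a descending piece, an outgoing arc, and the beginning of a loop. The rectangles are disjoint. By adaptedness, and since the loops are arbitrarily small, they miss the rest of the link. Push the link across them. In the same way, carry the second halves upwards to obtain the returning system at level $s_{i+1}$, and push across the resulting rectangles.

After doing this in every interval, no descending piece remains. The link consists of ascending arcs and disjoint embedded arcs lying in pages. A small tilt of the latter makes it positively transverse. Apply the inverse ambient isotopies to the open book.
\end{proof}

\section{Proof of Theorem~\ref{thm-1}}\label{sec:thm1}

\subsection{Nice knots are fibered}
Let $\pi$ be the knot group and $\varphi\colon\pi\to\Z$ its abelianisation. The Novikov ring $\Lambda$ consists of the formal integer combinations of elements of $\pi$ with finitely many terms below each value of $\varphi$. The order of an element of $\Lambda$ is the least value of $\varphi$ on its support.

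By the theorems of Sikorav~\cite{Sik}, Bieri--Neumann--Strebel~\cite[Theorem~E]{BNS} and Stallings~\cite{Sta}, the knot is fibered if and only if $H_1(\pi;\Lambda)=0$; see also~\cite{Fri}. We verify this by a lowest term argument, in the spirit of Brown's criterion~\cite{Bro}.

Let $\mu_e$ be the Wirtinger generator of a segment $e$, with $\varphi(\mu_e)=1$. At a crossing, denote the over-segments by $o,o'$ and the left and right under-segments by $l,r$. The relations are $\mu_o=\mu_{o'}$ and $\mu_l=\mu_o\mu_r\mu_o^{-1}$. By Fox calculus, the first homology relative to a base point is the left $\Lambda$-module with generators $X_e$ and relations
\begin{equation}\label{eq:fox}
X_o=X_{o'},\qquad X_l=(1-\mu_l)X_o+\mu_oX_r .
\end{equation}
This is the Burau block lifted to $\Lambda$. The boundary map sends $X_e$ to $\mu_e-1$, which is a unit. Hence $H_1(\pi;\Lambda)$ is isomorphic to the quotient by the relation $X_b=0$.

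Suppose that the diagram has an inversion datum showing that $K$ is nice. By Lemma~\ref{lem:cycles}, all directed cycles of $\Gamma$ have positive length. So there is a real function $h$ on the nodes such that
\[
h(y')<h(y)+\text{length}(y\to y')
\]
for every edge $y\to y'$.

Choose a number $h(e)$ for each segment $e\ne b$. Define the \emph{weight} of $e$ at an end to be $h(e)+1$ if $e$ is the right under-segment there, and $h(e)$ otherwise. By the displayed inequality, we can arrange that the weight is smaller than $h(y)$ at the node $y$ that $e$ leaves, and larger than $h(y')$ at the node $y'$ that it enters.

At a regular crossing, one segment enters and one leaves each node, and $h(o_c)>h(u_c)$. Relations~\eqref{eq:fox} express the leaving over-segment through the entering one. They express the leaving under-segment through the two entering segments.

At a singular crossing, both under-segments enter $u_c$, both over-segments leave $o_c$, and $h(u_c)>h(o_c)$. Here we write
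\[
X_o=X_{o'}=(1-\mu_l)^{-1}(X_l-\mu_oX_r).
\]

In all cases a leaving segment is expressed through segments of larger weight, and terms containing $X_b$ drop out. We obtain
\[
X_e=\sum_{e'\ne b}B_{ee'}X_{e'}\quad(e\ne b),\qquad
\operatorname{ord}B_{ee'}+h(e')>h(e).
\]
The series $\sum_{m\ge0}B^m$ therefore converges over $\Lambda$ and inverts $I-B$. All the $X_e$ vanish, and $K$ is fibered.

\subsection{Fibered knots are nice}
By Theorems~\ref{thm-2} and~\ref{thm-3}, a fibered knot is the closure of a P-fibered braid. For the unknot we can use $z^2-e^{2\pi it}$, so we may assume $n\ge2$. Take the diagram and inversion datum of Lemma~\ref{lem:word}, and let $\Delta_e$ be the increment of $a$ along a segment $e$.

For $s\in\Omega$, follow the quantity
\[
\Phi=\sum_{p=1}^n\Big(s_p+\frac12\Big)\Big(a_p-\frac p2\Big)
\]
once around the closed braid. A segment $e$ contributes $(s(e)+\frac12)\Delta_e$ to its change. At a positive crossing, $(i',j')=(j+k,i-k)$, and the jump of $\Phi$ is
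\[
k(\beta-\alpha-1)-\frac{j+j'+1}2 .
\]
At a negative crossing, $(i',j')=(j-k,i+k)$, and the jump is
\[
k(\alpha-\beta)+\frac{j+j'+1}2 .
\]
The total change is zero. Comparing with~\eqref{eq:d}, we get
\begin{equation}\label{eq:energy}
d(s)=\frac{1-n}2+\sum_ck_c\delta_c+\sum_e\Big(s(e)+\frac12\Big)\Delta_e .
\end{equation}
If $\delta_c\ne0$, the crossing is regular and $k_c\ge0$. If $\Delta_e\ne0$, it has the sign of $s(e)+\frac12$. Thus Lemma~\ref{lem:word}(4) gives
\[
d(s)\ge\frac{1-n}2+\sum_e\Big|s(e)+\frac12\Big|\,|\Delta_e|\ge0 .
\]
A bound on $d(s)$ bounds $s$ on all segments outside the leftmost position. The remaining values are then determined, because $\sum_ps_p$ is constant along the braid and $s(b)=0$. Hence $K$ is nice. \qed

\section{Proof of Theorem~\ref{thm-2}}\label{sec:thm2}

Let $(K,\theta)$ and $(L,\tau)$ be the two open books, with pages $F_s$ and $D_t$. After an isotopy, $K$ and $L$ are disjoint, and $\tau|_K$ and $\theta|_L$ are Morse functions with distinct critical values. A point of $K$ or $L$ is \emph{descending} if the corresponding function has negative derivative there. Adding small zigzags if necessary, fix descending points $x_K\in K$ and $x_L\in L$ in general position.

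Every definition and construction in this section is also made with the two open books interchanged.

Let $U\subset M\setminus(K\cup L)$ be the open set where $f=(\theta,\tau)$ is a submersion to the torus. The components of the fibers of $f|_U$ will be called \emph{leaves}. A \emph{$K$-strip} of \emph{level} $t$ is a continuous family of leaf segments in $D_t$, with one segment in each $F_s$ for $s$ in a closed interval. Its segments may end on the bindings.

\subsection{A common transversal}

\begin{lemma}\label{lem:trans}
After a small perturbation, there are a compact subset $P$ of a surface in $U$ transverse to the leaves, and finitely many $K$-strips and $L$-strips, with the following properties and their symmetric versions.
\begin{enumerate}
\item Each component of $P$ is mapped by $f$ homeomorphically onto a finite union of rectangles, with sides parallel to the axes, in a small disc of the torus.
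\item One end of each $K$-strip runs in $P$. The other runs in $P$, or in the closure of the descending part of $L$, or stays at $x_K$.
\item For each $s$, the intersection of $F_s$ with the union of $P$ and the $K$-strips is connected. It contains $x_K$ and all descending points of $L\cap F_s$.
\item All $K$-strips through $x_L$ have the same level.
\item The following three sets of values of $\theta$ are disjoint: those where a rectangle or a $K$-strip begins, those where one ends, and the levels of the $L$-strips.
\end{enumerate}
\end{lemma}
\begin{proof}
Short leaf segments issue from $x_K$, one in each $F_s$. They form a strip over the whole circle of values of $\theta$.

A short $K$-strip can also be attached to $L$ near each point in the closure of its descending part. This is clear at a descending point. At a minimum, use a page $D_t$ into which $\theta$ decreases. It has local coordinates $(y_1,y_2)$, with $y_2\ge0$, in which $\theta=\text{const}+y_1^2-y_2$. The level curves issuing from the descending side form a strip up to the critical level. Maxima are treated in the same way. Cover the closure of the descending part by finitely many such strips, only one of which contains $x_L$.

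Call all these strips, and their symmetric versions, \emph{anchors}. Their free ends form a compact subset of $U$.

Next we construct a compact set $C\subset U$ containing the free ends, such that all the sets $C\cap F_s$ and $C\cap D_t$ are connected. Remove thin open tubes around $K$ and $L$, missing the free ends. Perturb $\tau$ away from the bindings and anchors so that $f$ has only folds and cusps on the remaining compact manifold. Its singular set $Z$ is then a compact 1-manifold, which we take in general position with respect to the boundary.

Since $d\theta$ and $d\tau$ do not vanish, their restrictions to $Z$ vanish exactly at the cusps, and both functions are Morse on $Z$. Remove a much thinner open tube around $Z$, and call the result $C$. A thin tube around a curve in Morse position meets each level surface in disjoint open discs. So $C\cap F_s$ is obtained from the connected surface $F_s$ by removing a collar, then open discs, and then smaller open discs or half-discs along the boundary. It is connected, and so is $C\cap D_t$.

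There are finitely many disjoint small open transversal discs in $U$ that meet every leaf through $C$. This is the usual construction of cross-sections; compare~\cite{BW}. Cover $C$ by flow boxes, cover a section of each box by small discs, and slide these along the leaves off one another and off the discs already placed. We take the discs small enough that $f$ embeds each of them. Cover $C$ by finitely many compact sets $C_\nu$, each having a neighbourhood with a continuous projection $\pi_\nu$ along leaf segments to one of the discs.

Divide the torus into a fine grid of closed squares $S$, and let $S^+$ be slightly larger concentric squares. By compactness, for a sufficiently fine grid the following holds whenever $y\in C_\nu$ and $f(y)\in S$.
\begin{itemize}
\item The disc containing $\pi_\nu(y)$ contains a copy of $S^+$. We call it a \emph{tile} arising from $y$.
\item If also $y\in C_{\nu'}$, the leaf segment from $\pi_\nu(y)$ to $\pi_{\nu'}(y)$ extends to a family of leaf segments over $S^+$ joining the two tiles.
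\item If $y$ is the free end of a segment of an anchor, the leaf segment from its other end to $\pi_\nu(y)$ extends to a strip ending on the tile. This strip is defined wherever the free end of the anchor lies over $S^+$.
\end{itemize}
Let $P$ be the union of the tiles. For each pair of distinct tiles joined as in the second item, keep one $K$-strip and one $L$-strip from the family. Replace the anchors by all the strips in the third item. Properties (1), (2) and (4) hold. Property (5) is obtained by generic choices of the anchors, the squares and the levels.

To prove (3), fix a tile arising from $y_0$, and put $s_0=\theta(y_0)$. Consider all tiles over the same $\theta$-interval. For each of them, the points of $C\cap F_{s_0}$ from which it arises form a closed set. These finitely many closed sets cover the connected set $C\cap F_{s_0}$. If two of them meet, their tiles are connected through overlaps and $K$-strips, using at most one further tile over the same interval. One of the sets contains the free end of the anchor at $x_K$.

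Hence the given tile is connected to $x_K$. All these connections persist over its whole $\theta$-interval. Finally, every descending point of $L$ is joined to a tile by a $K$-strip. This proves (3).
\end{proof}

\subsection{Trees}
Call the values in Lemma~\ref{lem:trans}(5) \emph{marked}. Between each two consecutive marked values, choose a \emph{cut value}. Do this for both $\theta$ and $\tau$.

Regard the connected set in Lemma~\ref{lem:trans}(3) as a graph $G_s$. Its vertices are $x_K$, the ends of the $K$-strips on $L$, and the pieces into which the cut values of $\tau$ divide $P\cap F_s$. It has two kinds of edges. A \emph{cut point} joins two adjacent pieces. A \emph{connector} is one of the arcs into which $P$ divides the segments of the $K$-strips. There is exactly one edge at $x_K$.

This graph varies by isotopy, except where a rectangle or a strip begins or ends. At a beginning, pieces may lengthen, connectors may be subdivided by new pieces, and vertices and edges may be added. No two old vertices merge, because each piece spans only one marked value of $\tau$. The same fact shows that a piece subdividing an old connector is new. So the new graph contains a subdivision of the old one. At an end, the reverse happens.

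At each beginning or end, choose a spanning tree of the smaller graph and extend it to a spanning tree of the larger one. Any two spanning trees of a connected graph are related by replacing one edge at a time. We can therefore choose spanning trees $T_s\subset G_s$ whose only other changes are finitely many such replacements. Let these occur at distinct values of $\theta$ that are neither marked nor cut values.

Call the marked values, cut values and replacement values \emph{special}. Choose non-special values $s_i$ of $\theta$ so that each interval $[s_i,s_{i+1}]$ has length less than $1/2$ and contains at most one special value. Choose trees in the pages $D_t$, and values $t_j$ of $\tau$, symmetrically. All special values are fixed before the $s_i$ and $t_j$ are chosen.

\subsection{Weaving the bindings}
Orient the leaves by a local parameter $u$ with $d\theta\wedge d\tau\wedge du>0$, and near $P$ take $u=0$ on $P$. Interchanging the open books reverses $u$. In cylindrical coordinates at the bindings, one sees that $u$ increases away from a descending point of $L$ and decreases away from a descending point of $K$.

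Let $w>0$ be small compared with all previous choices. Thicken $T_s$ to a disc $N_s\subset F_s$ made of the following parts:
\begin{itemize}
\item the band $-w\le u\le2w$ over $P\cap F_s$, with a gap $|\tau-t|<w$ at each cut point that is not in $T_s$, where $t$ is its cut value;
\item the band $|\tau-t|\le w$ along each connector of $T_s$, where $t$ is its level;
\item a small disc around each descending point of $L$.
\end{itemize}
This is a tongue, and its base $\rho$ is an arc of $K$ around $x_K$. Replacing an edge of $T_s$ changes it by an exchange. The symmetric tongues in the pages $D_t$ occupy $-2w\le u\le w$ over $P$.

Let $K'$ be obtained by pushing $K$ across the tongues at the levels $s_i$, with the subarcs $\rho_i$ ordered as in Lemma~\ref{lem:tongue}. We let these subarcs fill $\rho$ except for very small gaps, and narrow the entire band along the connector at $x_K$ to $\tau\in\tau(\rho_i)$. Define $L'$ symmetrically, using the levels $t_j$. The narrowed bands contain no points of the other link.

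The boundary orientations of the pages give the following directions over $P$:
\[
\begin{array}{c|cccc}
u&-2w&-w&w&2w\\ \hline
\text{link}&L'&K'&L'&K'\\
\text{direction}&\theta\text{ ascends}&\tau\text{ descends}&\theta\text{ descends}&\tau\text{ ascends}
\end{array}
\]
Thus, wherever two bands meet, each contains the descending side of the other and misses its ascending side. The links $K'$ and $L'$ are disjoint.

We now check the hypotheses of Lemma~\ref{lem:tongue} for $J=L'$. Small isotopies of $L'$ between the pages $F_{s_i}$ are allowed, since they miss $K'$.

Away from the special values of $\theta$, the link $L'$ consists of parts of $L$, sides of bands over $P$, and arcs of small circles around descending points of $K$. These circles are ascending. They miss $N_s$, which approaches $K$ only along $\rho$. The gaps and connectors of $N_s$ lie at special values of $\tau$, away from all $t_j$. By the table, $N_s$ is adapted to $L'$. The same holds at a replacement value, where $L'$ has no extrema and the tongue changes by an exchange.

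It remains to examine the marked and cut values $s^*$ of $\theta$.

\smallskip
(i) \emph{A beginning or an end.} At a beginning, the new features of $L'$ are lower ends of bands and possibly a minimum of $L$. All of them are minima. Let the new branches of $N_s$ grow continuously just below this level, where no point of $L'$ is in their way. Near a minimum of $L$, shrink the small disc so that it excludes the ascending point and has the minimum on its boundary. The dividing level in Lemma~\ref{lem:tongue} is taken just below these changes. Ends are symmetric and give only maxima.

\smallskip
(ii) \emph{A cut value.} Each gap in a band of $L'$ gives a maximum at $s^*-w$ and a minimum at $s^*+w$.

\smallskip
(iii) \emph{Connectors of $L$-strips that do not end at $x_L$.} Such a connector leaves the descending side of a band in the direction of increasing $u$. It reaches the ascending side of a band or a small circle around $K$. Its lower side is therefore a maximum of $L'$ at $s^*-w$, and its upper side is a minimum at $s^*+w$.

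\smallskip
In (i)--(iii), each extremum other than those of $L$ is an arc in a page that crosses $\partial N_s$ exactly once. Tilt it slightly, so that the extremum occurs at that crossing point. The part inside the tongue then descends and the part outside ascends. So the tongues remain adapted.

\smallskip
(iv) \emph{The connectors at $x_L$.} Here $s^*=\theta(x_L)$. There is one narrow band in each $D_{t_j}$, joining a subarc of $L$ to an ascending side over $P$. These subarcs almost fill the descending arc $|\theta-s^*|\le w$ of $L$. The upper side of the highest band gives a minimum above $s^*$. The lower side of the lowest band gives a maximum below $s^*$.

Every other strand here ascends to the lower side of one band and follows it to $L$. It then descends through a very small gap, follows the upper side of the next band, and ascends again. The two sides lie in different pages $D_{t_j}$, so a small isotopy makes the whole strand ascending. This works for any order of the subarcs.

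By Lemma~\ref{lem:trans}(4), the descending point of $L$ near $x_L$ is a vertex of valence one in $T_s$. Between the maximum and the minimum just found, withdraw that branch of $N_s$ slightly from $L$. Its connector lies away from all $D_{t_j}$, so it misses the ascending strands. Let its boundary pass through the two extrema as it withdraws and returns. The tongues are again adapted.

\smallskip
In every interval, the maxima lie below the minima, and the adapted tongues change by isotopy and at most one exchange. Intervals containing a marked value have no exchange. By Lemma~\ref{lem:tongue}, the link $L'$ is positively transverse to the pages of an open book with binding $K'$ isotopic to $(K,\theta)$. By symmetry, $K'$ is positively transverse to the pages of an open book with binding $L'$ isotopic to $(L,\tau)$. \qed

\end{document}
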